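\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Der}{Der}
\def\Q{\mathbb{Q}}
\def\Qb{\overline{\mathbb{Q}}}
\def\CP{\mathcal{P}}
\def\CH{\mathcal{H}}
\def\OO{\mathcal{O}}
\def\gm{\mathfrak{m}}
\def\hK{\widehat{K}}

\begin{document}

\title{Finiteness of dicritical divisors and principal balances for vector fields in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An algebraic vector field in characteristic zero is shown to have only {\em finitely many} dicritical divisors, in every dimension. For a polynomial vector field their number is {\em bounded} in terms of the dimension and the degree, and over $\Qb$ an {\em algorithm} finds all of them. It follows that dicritical singularities of a foliation by curves can be eliminated by blow-ups with smooth centres. It also follows that a rational system of differential equations has finitely many principal balances, and that the existence of a Laurent principal balance, the main step of the Painlev\'e test, is decidable. These results come from a finiteness theorem for the Puiseux series solutions of an equation of order $r$ that depend on $r$ parameters. Finiteness is also proved for the dicritical divisors over the origin of a formal vector field. No reduction of singularities of vector fields is used.
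\end{abstract}

\section{Introduction}

Throughout, $k$ is an algebraically closed field of characteristic zero, $\Omega$ is the algebraic closure of the rational function field $k(\tau_1,\tau_2,\ldots)$, and $\CP=\bigcup_{e\geq 1}\Omega((x^{1/e}))$ is the field of Puiseux series. It has the valuation $\ord$ and the derivation $\delta=x\frac{d}{dx}$. If $\ord u\geq 0$, then $\res u$ is the constant term of $u$. For a polynomial $P$ in $y_0,\ldots,y_r$ we put $P_j=\partial P/\partial y_j$, and $P(y)=P(y,\delta y,\ldots,\delta^ry)$ for $y\in\CP$. A solution $y=\sum c_\nu x^\nu$ of $P(y)=0$ is {\bf general} if its coefficients generate a field of transcendence degree $r$ over $k$. Two series are {\bf equivalent} if a $k$-automorphism of $\Omega$, applied to the coefficients, takes one to the other.

Let $X$ be an irreducible variety of dimension $n$ over $k$ with function field $K$, and let $D\neq 0$ be a $k$-derivation of $K$. A {\bf divisor} of $K$ is a discrete valuation $v$ of $K/k$ whose residue field $\OO_v/\gm_v$ has transcendence degree $n-1$; in other words, it is a prime divisor on some normal birational model. It is {\bf transverse} if some $\partial\in KD$ satisfies
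$$\partial(\OO_v)\subseteq\OO_v,\qquad \partial(\gm_v)\not\subseteq\gm_v,$$
that is, if it is not invariant for the foliation defined by $D$. A transverse divisor whose centre on $X$ has codimension at least two is {\bf dicritical}. It describes an $(n-1)$-parameter family of trajectories passing through that centre.

\begin{theorem}\label{Tdic}
\begin{enumerate}
\item For any $X$ and $D$ there are only finitely many dicritical divisors.
\item If $D$ is a polynomial vector field of degree at most $d$ on $\mathbb{A}^n$ and $X=\mathbb{P}^n$, then their number is bounded by a computable function of $n$ and $d$.
\item If $k=\Qb$ and $X$ is projective, then there is an algorithm that finds all of them.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{Celim}
For a foliation by curves on a smooth projective variety $X$ there is a composition $Y\to X$ of blow-ups, with smooth centres lying over the singular set of the foliation, such that every exceptional divisor over $Y$ is invariant.
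\end{corollary}

Eliminating dicritical singularities is a part of the problem of reduction of singularities of vector fields. For $n=2$, statement 1 follows from Seidenberg's theorem \cite{Se}. For $n=3$ it can be deduced from the theorems of Panazzolo \cite{Pa} and McQuillan--Panazzolo \cite{MP}. We know of no proof in the literature of statement 1 for $n\geq 4$, or of statement 2 for $n\geq 3$. The existence of a reduction of singularities would not by itself give statement 2, since the number of blow-ups is unbounded already for linear vector fields in the plane.

The same question arises in the Painlev\'e test \cite{ARS, AvM}. Consider a system
\begin{equation}\label{sys}
g(z,w)\,\frac{dw_i}{dz}=f_i(z,w),\qquad i=1,\ldots,n,
\end{equation}
where $g\neq 0$ and the $f_i$ are polynomials over $k$ of degree at most $d$. A {\bf principal balance} is a solution $w$ in Puiseux series in $t=z-z_0$, with $z_0\in\Omega\setminus k$ and $g(z,w)\neq0$, such that $w$ is not a power series in $t$, and $z_0$ and the coefficients of $w$ generate a field of transcendence degree $n$ over $k$. We identify balances that differ by a $k$-automorphism of $\Omega$ and a substitution $t^{1/e}\mapsto\zeta t^{1/e}$, $\zeta^e=1$.

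\begin{theorem}\label{Tbal}
The number of principal balances of (\ref{sys}) is finite and is bounded by a computable function of $n$ and $d$. If $k=\Qb$, then there is an algorithm that finds all of them, to any prescribed order, and decides which of them are Laurent series.
\end{theorem}

Hu and Yan \cite{HY} regularize a system along a given principal balance, and Chiba \cite{Ch} studies the balances of vector fields with a quasi-homogeneous leading part. For an arbitrary system the leading exponents may be undetermined, so that there are infinitely many candidates to test. Baldwin and Hereman \cite{BH} single out the determination of all leading behaviours as the obstacle to automating the test. Theorem \ref{Tbal} removes this obstacle for principal balances. It says nothing about balances with fewer parameters.

Both theorems are deduced from the next one. For $r=0$ it reduces to the finiteness of the set of Puiseux roots of an algebraic equation.

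\begin{theorem}\label{Tgen}
Let $0\neq P\in k((x))[y_0,\ldots,y_r]$ have total degree at most $d$ in $y_0,\ldots,y_r$.
\begin{enumerate}
\item Up to equivalence, the equation $P(y)=0$ has at most $N(r,d)$ general solutions, where $N$ is a computable function.
\item If $k=\Qb$ and $P\in k[x][y_0,\ldots,y_r]$, then there is an algorithm that produces a finite list of general solutions containing all of them up to equivalence. It computes each of them to any order, together with the least common denominator of its exponents.
\end{enumerate}
\end{theorem}

{\it Example}. The equation $y\,\delta^2y=(\delta y)^2$ has the solutions $\tau_1x^\mu$ for all $\mu\in\Q$, so finiteness fails for solutions with $r-1$ parameters. The equation $\delta y=\lambda y$ has a general solution iff $\lambda\in\Q$. So the exponents cannot be bounded in terms of $r$ and $d$, and the equations having a general solution do not form a constructible set.

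Series solutions have long been studied by the Newton polygon method of Fine \cite{Fi}, developed by Grigoriev and Singer \cite{GS} and by J.~Cano \cite{Ca}; see \cite{CF} for the dimension of the space of solutions and \cite{DL} for decision problems. That method branches infinitely often whenever an exponent or a coefficient is left undetermined. The new step is Proposition \ref{Pkey}, which leaves only boundedly many branches that can lead to a general solution. It also applies to formal, and hence to holomorphic, germs.

\begin{theorem}\label{Tgerm}
Let $D\neq0$ be a formal vector field on $k[[z_1,\ldots,z_n]]$, $n\geq2$. Among the discrete valuations of $k((z_1,\ldots,z_n))$ that are centred at the maximal ideal and have residue field of transcendence degree $n-1$, only finitely many are transverse.
\end{theorem}

Section \ref{Sfin} contains the proof of Theorem \ref{Tgen}.(1), and Section \ref{Salg} the algorithm of Theorem \ref{Tgen}.(2). In Section \ref{Sdic}, general solutions are related to transverse divisors, which gives Theorems \ref{Tdic} and \ref{Tbal} and Corollary \ref{Celim}. Theorem \ref{Tgerm} is proved in Section \ref{Sgerm}.

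\section{General Puiseux solutions of an algebraic differential equation}\label{Sfin}

In this section we show that the difference between a fixed general solution and a variable one has boundedly many possible leading terms. A counting argument then gives Theorem \ref{Tgen}.(1).

{\it Definition}. An exponent $\lambda$ is a {\bf resonance} of $y=\sum c_\nu x^\nu\in\CP$ if $c_\lambda$ is transcendental over $k(c_\nu:\nu<\lambda)$. A series with resonances $\lambda_1<\lambda_2<\cdots$ is {\bf normalized} if $c_{\lambda_i}=\tau_i$ for all $i$.

The coefficients at the resonances form a transcendence basis of the field generated by all the coefficients. So a solution is general iff it has $r$ resonances, and every general solution is equivalent to a normalized one. The first lemma is the classical relation between parameters and exponents of the variational equation.

\begin{lemma}\label{Lvar}
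Let $F=k(x)$ or $k((x))$, let $0\neq P\in F[y_0,\ldots,y_r]$, and let $P(y)=0$. Then $y$ has at most $r$ resonances. Suppose that it has $r$ resonances $\lambda_1,\ldots,\lambda_r$. Then the ideal of polynomials in $F[y_0,\ldots,y_r]$ vanishing at $y$ is generated by an irreducible factor of $P$. If $P$ is irreducible, then $P_r(y)\neq0$, $\ord P_j(y)\geq\ord P_r(y)$ for all $j$, and
\begin{equation}\label{ind}
\sum_{j=0}^r\res\Big(\frac{P_j(y)}{P_r(y)}\Big)T^j=\prod_{i=1}^r(T-\lambda_i).
\end{equation}
\end{lemma}

{\it Proof}. Let $s\leq r$ be minimal such that $y,\ldots,\delta^sy$ are algebraically dependent over $F$, and let $G$ be their irreducible relation. Then $G_s(y)\neq0$. For a resonance $\lambda$, choose a $k$-derivation $\theta_\lambda$ of $\Omega$ that sends $c_\lambda$ to $1$ and the coefficients at the other resonances to $0$. Let it act on $\CP$ coefficientwise. It kills $F$ and commutes with $\delta$, and $\theta_\lambda y$ has leading term $x^\lambda$. Applying it to $G(y)=0$ gives
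\begin{equation}\label{vareq}
\sum_{j=0}^sG_j(y)\,\delta^j(\theta_\lambda y)=0.
\end{equation}
Let $b=\min_j\ord G_j(y)$ and let $g_j$ be the coefficient of $x^b$ in $G_j(y)$. The coefficient of $x^{b+\lambda}$ in (\ref{vareq}) shows that $\lambda$ is a root of the nonzero polynomial $\sum_jg_jT^j$. So there are at most $s$ resonances. If there are $r$, then $s=r$ and $g_r\neq0$. The ideal in question is then a prime of height one, so it is generated by $G$, and (\ref{ind}) holds for $G$. $\Box$

We need some model theory of algebraically closed valued fields. Let $\Omega'$ be an algebraically closed proper extension of $\Omega$, and let $\CH=\Omega'((x^{\mathbb{R}}))$ be the field of series with well-ordered real support. Both $\CP$ and $\CH$ are algebraically closed. We regard them as structures with sorts for the field, the value group and the residue field; `definable' means definable with parameters. Quantifier elimination (\cite{Ro}; see \cite{HHM}, Section 2.1) gives the following facts.
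\begin{itemize}
\item[(M1)] $\CP$ {\em is an elementary substructure of} $\CH$.
\item[(M2)] {\em In every model of their theory, a definable subset of the residue field is finite or cofinite, and a definable subset of the value group is a finite union of points and intervals.}
\item[(M3)] {\em The theory is decidable. For $k=\Qb$ this remains true with parameters from the computable valued field $\Omega(x^\nu:\nu\in\Q)$.}
\end{itemize}
By (M2) and compactness, for each formula with one free variable in the residue field there is a number $B$ such that, for all values of the parameters, either the set it defines or the complement of that set has at most $B$ elements. For a variable in the value group, there is a number $B$ such that the set has at most $B$ elements or contains an interval. By (M3), such a $B$ can be computed from the formula.

{\it Definition}. Let $Q\in\CP[u_0,\ldots,u_r]$ and $Q_j=\partial Q/\partial u_j$. A {\bf marked zero} of $Q$ is a pair $(u,m)\in\CP^{r+1}\times\Omega$ such that $Q(u)=0$, $u_0\neq0$, $Q_r(u)\neq0$ and, for all $j$,
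$$\ord Q_j(u)\geq\ord Q_r(u),\qquad \ord u_j\geq\ord u_0,\qquad \res(u_j/u_0)=m^j.$$
Put $\ell_u(T)=\sum_j\res(Q_j(u)/Q_r(u))T^j$. With $(u,m)$ running through the marked zeros, define
\begin{align*}
R(Q)&=\{m\;:\;\ell_u(m)=0,\ \ell_u'(m)\neq0\},\\
E(Q)&=\{\ord u_0\;:\;\ell_u(m)\neq0\},\\
C_\mu(Q)&=\{\res(u_0/x^\mu)\;:\;\ord u_0=\mu,\ m=\mu,\ \ell_u(\mu)\neq0\},\qquad \mu\in\Q.
\end{align*}
Here the $u_j$ are independent coordinates. The derivation $\delta$ does not occur in the definition.

\begin{proposition}\label{Pkey}
There is a computable function $B(r,d)$ such that, if $\deg Q\leq d$, each of the sets $R(Q)$, $E(Q)$ and $C_\mu(Q)$ has at most $B(r,d)$ elements.
\end{proposition}

{\it Proof}. The three sets are defined by formulas that depend only on $r$ and $d$. The parameters are the coefficients of $Q$ and, for the third set, $x^\mu\in\CP$ and $\mu\in\Omega$. So it suffices to show that the sets are finite.

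Let $(u,m)$ be a marked zero of $Q$ over $\CH$, and let $cx^\gamma$ be the leading term of $u_0$. Then $u_j=cm^jx^\gamma+\cdots$, the dots denoting terms of higher order. Every derivation $\theta$ of $\CH$ that kills $\CP$ satisfies
\begin{equation}\label{tan}
\sum_{j=0}^r\frac{Q_j(u)}{Q_r(u)}\,\theta(u_j)=0.
\end{equation}

First let $\theta$ be an $\Omega$-derivation of $\Omega'$ acting coefficientwise. The coefficient of $x^\gamma$ in (\ref{tan}) gives
\begin{equation}\label{lead}
\ell_u(m)\,\theta(c)+c\,\ell_u'(m)\,\theta(m)=0.
\end{equation}
If $R(Q)$ is infinite, then it is cofinite. By (M1) there is then a marked zero over $\CH$ with $m\notin\Omega$ and $\ell_u(m)=0\neq\ell'_u(m)$. Choosing $\theta$ with $\theta(m)=1$ contradicts (\ref{lead}). If $C_\mu(Q)$ is infinite, there is likewise a marked zero with $m=\mu$, $c\notin\Omega$ and $\ell_u(m)\neq0$. Now $\theta(m)=0$, and choosing $\theta(c)=1$ contradicts (\ref{lead}).

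If $E(Q)$ is infinite, then it contains an interval. By (M1) there is a marked zero over $\CH$ with $\gamma$ irrational and $\ell_u(m)\neq0$. Choose a $\Q$-linear map $\psi:\mathbb{R}\to\Q$ with $\psi(1)=0$ and $\psi(\gamma)=1$. Then
$$\theta\Big(\sum a_\nu x^\nu\Big)=\sum\psi(\nu)a_\nu x^\nu$$
is a derivation of $\CH$ that kills $\CP$. The coefficient of $x^\gamma$ on the left of (\ref{tan}) is now $c\,\ell_u(m)\neq 0$, a contradiction. $\Box$

\begin{corollary}\label{Clead}
Let $P$ be irreducible over $k(x)$ or $k((x))$, let $y$ be a general solution, and let $\varphi\in\CP$, $\varphi\neq y$. Put $Q=P(\varphi+u_0,\delta\varphi+u_1,\ldots,\delta^r\varphi+u_r)$, and let $cx^\mu$ be the leading term of $y-\varphi$. If $\mu$ is a resonance of $y$, then $\mu\in R(Q)$. Otherwise $\mu\in E(Q)$ and $c\in C_\mu(Q)$.
\end{corollary}

{\it Proof}. Put $u_j=\delta^j(y-\varphi)$. By Lemma \ref{Lvar}, $(u,\mu)$ is a marked zero of $Q$ and $\ell_u$ is the polynomial (\ref{ind}). Its roots are the resonances of $y$, and they are simple. $\Box$

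\begin{lemma}\label{Lcount}
Let $S\subseteq\CP$. Suppose that, for each $\varphi\in S$, the differences $y-\varphi$ with $y\in S\setminus\{\varphi\}$ have at most $M$ distinct leading terms. Then $|S|\leq2^M$.
\end{lemma}

{\it Proof}. We may assume that $S$ is finite and $|S|\geq2$, and we use induction on $|S|$. Let $\mu$ be the least order of a difference of two elements. The coefficient of $x^\mu$ splits $S$ into $q\geq2$ classes. For each $\varphi$, exactly $q-1$ of the leading terms have order $\mu$, and none of these comes from the class of $\varphi$. So each class satisfies the hypothesis with $M-q+1$ in place of $M$. Hence $|S|\leq q\,2^{M-q+1}\leq2^M$. $\Box$

{\bf Proof of Theorem \ref{Tgen}.(1)}. Suppose first that $P$ is irreducible. Let $S$ be the set of normalized general solutions, let $B=B(r,d)$, and fix $\varphi\in S$. Let $cx^\mu$ be the leading term of $y-\varphi$ for another $y\in S$, and apply Corollary \ref{Clead}.

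If $\mu$ is not a resonance of $y$, there are at most $B^2$ possibilities for $(\mu,c)$. If $\mu$ is a resonance of $y$, there are at most $B$ possibilities for $\mu$, and $\mu$ determines $c$. Indeed, $y$ and $\varphi$ have the same resonances below $\mu$. If there are $i-1$ of them, then $c$ is $\tau_i$ minus the coefficient of $x^\mu$ in $\varphi$.

By Lemma \ref{Lcount}, $|S|\leq2^{B^2+B}$. An arbitrary $P$ has at most $d$ irreducible factors, so we can take $N(r,d)=d\,2^{B^2+B}$. $\Box$

\section{An algorithm for finding the general Puiseux solutions}\label{Salg}

In this section $k=\Qb$, and Theorem \ref{Tgen}.(2) is proved. By Lemma \ref{Lvar}, we may assume that $P\in k[x][y_0,\ldots,y_r]$ is irreducible and involves $y_r$. Let $K$ be the field of fractions of $k[x][y_0,\ldots,y_r]/(P)$, with the unique $k$-derivation $\delta$ such that $\delta x=x$ and $\delta y_j=y_{j+1}$ for $j<r$. By the same lemma, a general solution $y$ defines an embedding $K\to\CP$, $f\mapsto f(y)$, that commutes with $\delta$.

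The sets in Proposition \ref{Pkey} can be computed whenever the coefficients of $Q$ are finite sums of terms. By (M3) we can find their cardinalities and test membership, so it remains to enumerate $\Omega$ or $\Q$.

\begin{lemma}\label{Lres}
One can compute a number $\Lambda$ such that all resonances of all general solutions of $P$ are at most $\Lambda$.
\end{lemma}

{\it Proof}. Let $y$ be a general solution with resonances $\lambda_i$, and let $f\in K$. Put $K_f=k(x,f,\delta f,\ldots)$ and $s=\trdeg_{k(x)}K_f$. Let $A_f$ be the irreducible relation between $f,\ldots,\delta^sf$ over $k[x]$. It does not depend on $y$ and can be computed by elimination. We claim that $f(y)$ is a general solution of $A_f$.

The matrix $(\theta_{\lambda_i}\delta^jy)$, $1\leq i\leq r$, $0\leq j<r$, is invertible, because the leading coefficient of its determinant is the Vandermonde determinant of the $\lambda_i$. So the $\theta_{\lambda_i}$ form a $\CP$-basis of $\Der_{k(x)}(K,\CP)$. Derivations of $K_f$ extend to $K$, so the restrictions of the $\theta_{\lambda_i}$ span the $s$-dimensional space $\Der_{k(x)}(K_f,\CP)$. An $\Omega$-linear combination of them that kills all coefficients of $f(y)$ vanishes on $K_f$. Hence these coefficients have transcendence degree at least $s$, and the claim follows from Lemma \ref{Lvar}.

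Take $f=P_j/P_r$. By (\ref{ind}), $\ell_j=\res f(y)$ is a rational number, so $0$ is not a resonance of $f(y)$. If $\ell_j\neq0$, then Corollary \ref{Clead} with $\varphi=0$ gives $\ell_j\in C_0(A_f)$. So the polynomial (\ref{ind}) belongs to a computable finite set, and we can bound the rational roots of the members of this set. $\Box$

Let $\varphi\neq0$ be a finite sum of terms with largest exponent $\mu$, and let $0\neq G\in k[x][y_0,\ldots,y_r]$. We write $\partial^\alpha G$ for the partial derivatives with respect to the $y_j$.

{\it Definition}. The polynomial $G$ is {\bf settled} at $\varphi$ if
$$\ord G(\varphi)\leq\ord\partial^\alpha G(\varphi)+|\alpha|\mu\quad\text{for all }\alpha\neq0.$$

In this case $G(\varphi)\neq0$. By Taylor's formula, $G(\varphi+u)$ has the same leading term as $G(\varphi)$ whenever $\ord u>\mu$, and $G$ remains settled when further terms of order greater than $\mu$ are added to $\varphi$.

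Put $b=\min_j\ord G_j(\varphi)$. If $b$ is finite, put $\chi(T)=\sum_j g_jT^j\neq0$, where $g_j$ is the coefficient of $x^b$ in $G_j(\varphi)$. Consider the condition
\begin{equation}\label{lin}
b<\infty\quad\text{and}\quad\ord\partial^\alpha G(\varphi)+|\alpha|\mu\geq b+\mu\quad\text{for all }|\alpha|\geq2.
\end{equation}
Suppose that it holds, that $u$ and $u'$ have order greater than $\mu$, and that $u-u'$ has leading term $cx^\nu$. Then Taylor's formula gives
\begin{equation}\label{step}
G(\varphi+u)-G(\varphi+u')=c\,\chi(\nu)\,x^{b+\nu}+\cdots.
\end{equation}

{\it Definition}. The sum $\varphi$ is {\bf regular} if (\ref{lin}) holds for $G=P$, $\ord P(\varphi)>b+\mu$, and $\chi$ has no rational root greater than $\mu$.

The next two lemmas are known in substance. The first goes back to Hurwitz (see \cite{DL}), and the second is the stabilization argument of \cite{GS, Ca}. We include the proofs in the form needed here.

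\begin{lemma}\label{Lreg}
If $\varphi$ is regular, then there is exactly one solution $\varphi+u\in\CP$ of $P$ with $\ord u>\mu$. Its coefficients lie in the field generated over $k$ by those of $\varphi$, and its exponents lie in the group generated by $1$ and those of $\varphi$.
\end{lemma}

{\it Proof}. Uniqueness follows from (\ref{step}). For existence, start with $u=0$. If $P(\varphi+u)$ has leading term $ax^{b+\nu}$, then $\nu>\mu$, and subtracting $a\chi(\nu)^{-1}x^\nu$ from $u$ raises its order. The process stays within the stated field and group. The group is cyclic, so the process converges. $\Box$

\begin{lemma}\label{Lacc}
Let $\varphi_i=\sum_{j\leq i}c_jx^{\mu_j}$, $i\geq1$, where $c_j\neq0$ and $\mu_1<\mu_2<\cdots$ are rational. If $P$ is settled at no $\varphi_i$, then the $\mu_i$ have a common denominator, and $\sum c_jx^{\mu_j}$ is a solution of $P$.
\end{lemma}

{\it Proof}. Among the nonzero $\partial^\alpha P$ that are settled at no $\varphi_i$, choose $G$ with $|\alpha|$ maximal. It has positive degree in the $y_j$, since nonzero elements of $k[x]$ are settled. For large $i$, all nonzero $\partial^\beta G$ with $\beta\neq0$ are settled at $\varphi_i$. Applying this to the first derivatives shows that $b$ and $\chi$ no longer depend on $i$, and that (\ref{lin}) holds at $\varphi_i$. Since $G$ is not settled, $\ord G(\varphi_i)>b+\mu_i$. By (\ref{step}),
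$$G(\varphi_{i+1})-G(\varphi_i)=c_{i+1}\chi(\mu_{i+1})x^{b+\mu_{i+1}}+\cdots.$$
For large $i$ we have $\chi(\mu_{i+1})\neq0$, and hence $\ord G(\varphi_i)=b+\mu_{i+1}$. Both $\ord G(\varphi_i)$ and $b$ lie in the group generated by $1,\mu_1,\ldots,\mu_i$, so $\mu_{i+1}$ does too. Thus there is a common denominator, and $\mu_i\to\infty$.

The orders of the $\partial^\alpha P(\varphi_i)$ are bounded below and $P$ is never settled. Therefore $\ord P(\varphi_i)\to\infty$. $\Box$

{\bf Proof of Theorem \ref{Tgen}.(2)}. We build a tree of normalized finite sums with root $0$. For a node $\varphi$, let $Q$ be as in Corollary \ref{Clead}. The children of $\varphi$ are the sums $\varphi+cx^\nu$, with $\nu$ greater than the exponents of $\varphi$, of the following two kinds:
\begin{itemize}
\item $\nu\in E(Q)$, and $c\in C_\nu(Q)$ is algebraic over the field generated by the coefficients of $\varphi$;
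\item $\nu\in R(Q)\cap\Q$, and $c$ is the first unused $\tau_i$.
\end{itemize}
A node $\varphi\neq0$ is given no children in any of these decidable cases:
\begin{itemize}
\item[(a)] $P$ is settled at $\varphi$;
\item[(b)] $\varphi$ has fewer than $r$ resonances and its largest exponent is at least $\Lambda$;
\item[(c)] $\varphi$ is regular.
\end{itemize}

Each node has finitely many children, and they can be computed. Suppose that the tree has an infinite branch $(\varphi_i)$. By (a) and Lemma \ref{Lacc}, it converges to a solution $y\in\CP$. By (b), $y$ is general, so $P_r(y)\neq0$. Hence $b$ and $\chi$, taken for $G=P$ at $\varphi_i$, are eventually constant. Since $\mu_i\to\infty$, for large $i$ condition (\ref{lin}) holds and $\mu_i$ exceeds all rational roots of $\chi$. As $P$ is not settled, $\ord P(\varphi_i)>b+\mu_i$. So $\varphi_i$ is regular, contrary to (c). By K\"onig's lemma the tree is finite.

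We output the nodes with $r$ resonances that are themselves solutions, and the solutions given by Lemma \ref{Lreg} at the regular nodes with $r$ resonances. All of these are general, and Lemma \ref{Lreg} gives their terms and their denominators.

Conversely, let $y$ be a normalized general solution. By Corollary \ref{Clead}, its successive truncations follow a branch of the tree. They are not stopped by (a), since $P(y)=0$, nor by (b), by Lemma \ref{Lres}. So either $y$ is a node or it extends a regular node $\varphi$. In the second case $\varphi$ has $r$ resonances by Lemma \ref{Lreg}. In both cases $y$ is in the output. $\Box$

\section{Dicritical divisors and principal balances of an algebraic vector field}\label{Sdic}

In this section, Theorems \ref{Tdic} and \ref{Tbal} and Corollary \ref{Celim} are proved. Let $K/k$ be a function field of transcendence degree $r+1$ with a derivation $D\neq0$.

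Let $v$ be transverse. We can choose $\partial\in KD$ preserving $\OO_v$ and a uniformizer $t$ with $\partial t=1$. By Zariski's lemma (\cite{Za}, Lemma 4), the completion of $K$ is
\begin{equation}\label{zar}
\hK=\kappa((t)),\qquad \kappa=\ker\partial,\qquad \partial=d/dt.
\end{equation}
In particular, $Dx\neq0$ for every nonzero $x\in\gm_v$.

Fix $x\in K$ with $Dx\neq0$ and put $\delta=xD/Dx$. By Kolchin's primitive element theorem \cite{Ko}, some $k(x)$-linear combination $\eta$ of any given generators of $K$ generates $K$ over $k(x)$ as a differential field. Then $K=k(x,\eta,\ldots,\delta^r\eta)$. Let $P$ be the irreducible relation between $\eta,\ldots,\delta^r\eta$ over $k[x]$. By Lemma \ref{Lvar}, each general solution of $P$ embeds $K$ in $\CP$.

\begin{proposition}\label{Pcor}
The valuations of $K$ induced by the general solutions of $P$ are, up to scaling, exactly the transverse divisors with $v(x)>0$.
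\end{proposition}

{\it Proof}. Let $v$ be transverse with $v(x)=e>0$. Embed the field $\kappa$ of (\ref{zar}) in $\Omega$. A choice of an $e$-th root of $x$ identifies $\overline{\kappa}((t))$ with $\overline{\kappa}((x^{1/e}))\subseteq\CP$. The two derivations called $\delta$ agree, since both are multiples of $d/dt$ that send $x$ to $x$. So the image $y$ of $\eta$ is a solution of $P$. The field generated by its coefficients lies in $\overline{\kappa}$. It contains all coefficients of all elements of $K$, and hence contains the residue field $\kappa$. So $y$ is general, and it induces $v$.

Conversely, let $y=\sum c_\nu x^\nu\in\Omega((x^{1/e}))$ be general. Let $v$ be the induced valuation and $\hK$ the closure of $K$ in $\Omega((x^{1/e}))$. It is stable under $\delta$. If $f\in\hK$ has leading term $cx^\mu$, then
$$\prod_{i=1}^M\frac{\delta-\mu-i/e}{-i/e}\,f\;\longrightarrow\; cx^\mu\qquad(M\to\infty).$$
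Hence $\hK$ contains every term of each of its elements. In particular $c_\nu^e=(c_\nu x^\nu)^ex^{-e\nu}\in\hK$. So the residue field has transcendence degree $r$, and $v$ is a divisor. We have $\delta(\OO_v)\subseteq\gm_v$, and $\delta\pi/\pi$ is a unit for any uniformizer $\pi\in K$. Thus $\partial=\pi^{-1}\delta$ shows that $v$ is transverse. $\Box$

{\it Remark}. The proof also shows that the group $\ord(K^*)$ is generated by $1$ and the exponents of $y$.

\begin{corollary}\label{Cx}
For each $x\in K^*$ there are finitely many transverse divisors with $v(x)>0$. If $K=k(z_1,\ldots,z_n)$, and $x$ and the $Dz_i$ have degree at most $d$, then their number is bounded by a computable function of $n$ and $d$. If $k=\Qb$, they can be computed.
\end{corollary}

{\it Proof}. We may assume that $Dx\neq0$. Equivalent solutions induce the same valuation, so finiteness follows from Proposition \ref{Pcor} and Theorem \ref{Tgen}.(1).

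For the bound, take $\eta$ to be a $k(x)$-linear combination of the $z_i$. Then $\eta,\ldots,\delta^r\eta$ are $k(x)$-linear combinations of the rational functions $\delta^jz_i$, $j\leq r$, whose degrees are bounded in terms of $n$ and $d$. Over $k(x)$, the hypersurface $P=0$ is the closure of the image of the generic fibre of $x$ under the map $(\eta,\ldots,\delta^r\eta)$. So B\'ezout's theorem gives a computable bound for the degree of $P$ in the $y_j$, and Theorem \ref{Tgen}.(1) applies.

For $k=\Qb$, the element $\eta$ and the polynomial $P$ can be found by search and elimination. Theorem \ref{Tgen}.(2) then gives the leading term of any $f\in K^*$ for each of the valuations. This determines the centre of each valuation on any projective model. Blowing up the centres repeatedly leads to a model on which all of them are divisors (\cite{KM}, Lemma 2.45), and there repetitions can be removed. $\Box$

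\begin{lemma}\label{Lcen}
Let $v$ be a transverse divisor with centre $\xi$ on $X$. Suppose that some $D_0\in KD$ preserves $\OO_{X,\xi}$ and satisfies $D_0z=1$ for some $z\in\OO_{X,\xi}$. Then $\xi$ has codimension one.
\end{lemma}

{\it Proof}. Embed $\OO_{X,\xi}$ in $\kappa[[t]]$ by (\ref{zar}). On $K$ we have $d/dt=z'(t)D_0$, so $s=z(t)-z(0)$ is nonzero. For $f\in\OO_{X,\xi}$ put
$$\varepsilon(f)=f-\sum_{j\geq0}(D_0^jf)(\xi)\,\frac{s^j}{j!}.$$
Then $\varepsilon(f)\in t\kappa[[t]]$ and $\varepsilon(f)'=z'\,\varepsilon(D_0f)$. By induction, every $\varepsilon(f)$ is divisible by every power of $t$, so $\varepsilon=0$. Hence $K\subseteq k(\xi)((s))$, and the residue field of $v$ is $k(\xi)$. Since $v$ is a divisor, $\xi$ has codimension one. $\Box$

{\bf Proof of Theorem \ref{Tdic}}. Choose $z\in K$ with $Dz\neq0$. On some dense open set both $z$ and $D_0=D/Dz$ are regular. By Lemma \ref{Lcen}, every dicritical divisor has its centre in the complement $Z$ of this set. Cover $X$ by finitely many affine open sets, and on each choose a nonzero regular function $x$ vanishing on $Z$. Each dicritical divisor satisfies $v(x)>0$ for one of these functions. So statements 1 and 3 follow from Corollary \ref{Cx}. For statement 2, choose $i$ with $Dz_i\neq0$ and take for $x$ the $n+1$ functions $Dz_i,1/z_1,\ldots,1/z_n$. $\Box$

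{\bf Proof of Corollary \ref{Celim}}. By Lemma \ref{Lcen}, the finitely many dicritical divisors have their centres in the singular set of the foliation. Blow up their centres repeatedly until each of them is a divisor. The result is the blow-up of an ideal with zeros in the singular set. By Hironaka's principalization theorem \cite{Hi}, it is dominated by a composition $Y\to X$ of the required kind. A transverse divisor exceptional over $Y$ would be dicritical over $X$, and hence would already be a divisor on $Y$. So there is none. $\Box$

{\bf Proof of Theorem \ref{Tbal}}. Let $K=k(z,w_1,\ldots,w_n)$ and $D=g\,\partial_z+\sum f_i\,\partial_{w_i}$. Take a principal balance $w(t)$, and let $K'$ be the field generated over $k$ by $z=z_0+t$ and the $w_i(t)$. It is stable under $d/dt$ and has transcendence degree $s+1$ for some $s\leq n$. Since $w$ is not a power series, some derivative of some $w_i$ has negative order. So $K'$ contains an element $x\neq0$ of positive order.

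Expand all elements of $K'$ as Puiseux series in $x$, and let $C$ be the algebraic closure of the field generated by their coefficients. Lemma \ref{Lvar}, applied to a primitive element $\eta$ of $K'$ over $k(x)$, gives $\trdeg_kC\leq s$. The field $C$ contains the constant term $z_0$ of $z$ and the coefficients of $t=z-z_0$. By reversion of series it contains the coefficients of $w(t)$. Hence $\trdeg_k C\geq n$. It follows that $s=n$, that $K'\simeq K$, and that $\eta$ is a general solution. By Proposition \ref{Pcor}, the order in $t$ defines a transverse divisor $v$ of $K$.

If all the $w_i$ and $1/g$ had nonnegative order, then so would all derivatives of $w$, by (\ref{sys}). So $v$ is positive on one of $g,1/w_1,\ldots,1/w_n$, and Corollary \ref{Cx} bounds the number of such $v$.

The divisor $v$ determines the balance. Indeed, the balance is a continuous embedding of $\hK$ that sends the field of constants $\kappa$ into $\Omega$. Let $z_0\in\kappa$ be the residue of $z$ and $e=v(z-z_0)$. Then $\hK=\kappa((\pi))$, where $\pi^e=c(z-z_0)$ for some $c\in\kappa^*$. So the embedding is determined by its restriction to $\kappa$ and the choice of an $e$-th root. These are exactly the identifications in the definition of a balance.

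For $k=\Qb$, compute the embeddings $K\to\CP$ for $x=g,1/w_1,\ldots,1/w_n$ by Corollary \ref{Cx}. Keep those for which $\ord z\geq0$ and $z_0=\res z\notin k$. Reversion of $t=z-z_0$ gives a solution $w(t)$ with $n$ parameters. It is a Laurent series iff $\ord t$ generates $\ord(K^*)$, and this group is known by Theorem \ref{Tgen}.(2) and the Remark above. It is a power series iff, in addition, all $\ord w_i\geq0$. Discarding the power series leaves exactly the principal balances. $\Box$

{\it Example}. For $n,d\geq2$, the vector field $\sum_i(z_i^d-z_i)\partial_{z_i}$ has linear part $(d-1)\,{\rm Id}$ at each of the $(d-1)^n$ points with $z_1^{d-1}=\cdots=z_n^{d-1}=1$. Blowing up any of these points gives a dicritical divisor.

{\it Question}. {\em For fixed $n$, is the optimal bound in Theorem \ref{Tdic}.(2) of order $d^n$?}

\section{Dicritical divisors of a formal vector field}\label{Sgerm}

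In this section, Theorem \ref{Tgerm} is proved. A formal vector field need not give an algebraic differential equation, so the derivatives $P_j$ are replaced by Jacobian minors.

Let $A=k[[z_1,\ldots,z_n]]$. Elements of $A$ can be evaluated at tuples of positive order in $\CP$ or in $\CH$. More generally, substitution makes both fields Henselian valued fields with a separated analytic $k[[x]]$-structure in the sense of Cluckers, Lipshitz and Robinson \cite{CLR}. The leading coefficient is an angular component map. By \cite{CLR}, Theorem 4.2, the theory of such fields eliminates valued field quantifiers. Thus every formula is equivalent to a Boolean combination of ring formulas in the residue variables and the leading coefficients of terms, and of ordered group formulas in the value variables and the orders of terms. Our residue fields are algebraically closed and our value groups are divisible. So (M1) and (M2) remain true when symbols for the elements of $A$ are added to the language.

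{\bf Proof of Theorem \ref{Tgerm}}. Put $x=z_1$ and $r=n-1$. By (\ref{zar}), we may assume that $Dx\neq0$. The derivation $\delta=xD/Dx$ preserves $A[1/Dx]$. As in the first half of the proof of Proposition \ref{Pcor}, each valuation in question is induced by an embedding of $A[1/Dx]$ in $\CP$ that commutes with $\delta$. On $A$ this embedding is local, so it is the substitution of a tuple $(x,z)$, where $z=(z_2(x),\ldots,z_n(x))$ has positive order. The coefficients of $z$ have transcendence degree $r$.

Take any finite set $V$ of such valuations. We bound $|V|$ in terms of $D$. Let $e$ be a common denominator of all the exponents that occur, and let $p>n$ be a prime not dividing $e$. To each tuple $z$ attach the series
$$y=\sum_{j=2}^nx^{j/p}z_j(x).$$
The exponents of different summands are distinct modulo $\frac1e\mathbb{Z}$. So $y$ determines $z$ and has exactly $r$ resonances. After applying automorphisms of $\Omega$, we obtain a set $S$ of $|V|$ distinct normalized series.

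For $0\leq i\leq r$ put
$$Y_i=\sum_{j=2}^nx^{j/p}(\delta+j/p)^iz_j.$$
This is a linear combination of the fixed elements $\delta^lz_j\in A[1/Dx]$, $l\leq r$, with coefficients in $k(x^{1/p})$. We regard it as a function of $z_2,\ldots,z_n$, defined at the tuples of positive order where $Dx\neq0$. For the tuple $z$ attached to $y\in S$ we have $Y_i(z)=\delta^iy$.

Let $\Delta_i$ be $(-1)^i$ times the minor of the $(r+1)\times r$ matrix $(\partial Y_l/\partial z_j)$ obtained by omitting the row $l=i$. Expanding a determinant with a repeated column gives $\sum_i\Delta_i\,\partial Y_i/\partial z_j=0$ for every $j$. All the derivations $\theta_\lambda$ and $\theta$ used in Section \ref{Sfin} act term by term and kill $k(x^{1/p})$. So they obey the chain rule for elements of $A$, and therefore
\begin{equation}\label{jac}
\sum_{i=0}^r\Delta_i(z)\,\theta(Y_i(z))=0
\end{equation}
at every tuple $z$ where the $Y_i$ are defined.

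Let $y\in S$ have tuple $z$. The matrix $(\theta_\lambda\delta^iy)_{\lambda,\,i<r}$ is invertible, as in the proof of Lemma \ref{Lres}. By the chain rule, $\Delta_r(z)\neq0$. Now (\ref{jac}) takes the place of (\ref{vareq}). It shows that $\ord\Delta_i(z)\geq\ord\Delta_r(z)$ for all $i$, and that (\ref{ind}) holds with $\Delta_i(z)$ in place of $P_i(y)$.

Fix $\varphi\in S$. In the definition of a marked zero, replace the zeros of $Q$ by the points $u=(Y_i(z)-\delta^i\varphi)_i$, with $z$ running through the domain of the $Y_i$, and replace $Q_i(u)$ by $\Delta_i(z)$. The resulting sets $R$, $E$ and $C_\mu$ are defined by formulas that depend only on $D$, with parameters in $\CP$. The proof of Proposition \ref{Pkey} used the equation $Q(u)=0$ only to obtain (\ref{tan}), which now follows from (\ref{jac}). So these sets have at most $B$ elements, where $B$ depends only on $D$.

Exactly as in Corollary \ref{Clead} and the proof of Theorem \ref{Tgen}.(1), the differences $y-\varphi$, $y\in S\setminus\{\varphi\}$, have at most $B^2+B$ distinct leading terms. By Lemma \ref{Lcount}, $|V|\leq2^{B^2+B}$. $\Box$

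\end{document}
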